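\documentclass[a4paper,11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{fact}[thm]{Fact}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\newcommand{\FZ}{\mathbb{F}_2 \times \mathbb{Z}}
\newcommand{\hull}{\mathrm{hull}}
\newcommand{\link}{\mathrm{link}}

\title{Virtual retracts of right-angled Artin groups:\\ a converse to the theorem of Haglund and Wise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The fundamental group of a compact special cube complex is a virtual retract of a right-angled Artin group. We prove the converse, up to finite index, for groups which do not contain $\FZ$. In particular, a group is hyperbolic and cubulable if and only if it does not contain $\mathbb{Z}^2$ and one of its finite-index subgroups is a virtual retract of a right-angled Artin group. The proof goes through a procedure which kills convex subgroups of an arbitrary compact special group without creating new direct products.
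\end{abstract}

\tableofcontents

\section{Introduction}

\noindent
A subgroup $H \leq G$ is a \emph{virtual retract} if the identity of $H$ extends to a morphism $G' \to H$ defined on a finite-index subgroup $G' \leq G$. Haglund and Wise proved in \cite{HW} that the fundamental group of a compact special cube complex is a virtual retract of a right-angled Artin group. Genevois extended their theorem in \cite{Gen}, with quasi-median graphs in place of cube complexes and graph products in place of right-angled Artin groups.

\medskip \noindent
Both theorems turn a geometric hypothesis into an algebraic conclusion. Many applications, such as linearity or conjugacy separability \cite{Min}, only use this conclusion. Others require the cube complex itself. For instance, a virtually compact special group
\begin{itemize}
	\item has a finite-index subgroup which is CAT(0);
	\item is hyperbolic if it does not contain $\mathbb{Z}^2$, and is hyperbolic relative to virtually abelian subgroups if it does not contain $\FZ$ (see \cite{GenRel});
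	\item has separable quasiconvex subgroups \cite{HW} and admits an Anosov representation \cite{DFWZ}, if it is hyperbolic.
\end{itemize}
So it is natural to ask whether the cube complex can be recovered from the retraction. The difficulty is that a retract can be badly placed with respect to the hyperplanes of the ambient group. Its convex hull need not be cocompact, and its hyperplane-stabilisers may be distorted or infinitely generated (see Section~\ref{section:warmup}). Our main result shows that a cube complex can nevertheless be recovered in the absence of $\FZ$.

\begin{thm}\label{thm:Main}
Let $H$ be a virtual retract of a virtually compact special group. If $H$ does not contain $\FZ$, then $H$ is virtually compact special.
\end{thm}

\noindent
No hyperbolicity is required of the ambient group. To our knowledge, the statement is new even when $H$ is hyperbolic. Graph products of virtually compact special groups over finite graphs are virtually compact special \cite{HWY}, so we obtain the following characterisation.

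\begin{cor}\label{cor:Characterisation}
For a group $G$ which does not contain $\FZ$, the following are equivalent:
\begin{itemize}
	\item $G$ is virtually compact special;
	\item some finite-index subgroup of $G$ is a virtual retract of a finitely generated right-angled Artin group;
	\item some finite-index subgroup of $G$ is a virtual retract of a graph product of virtually compact special groups over a finite graph.
\end{itemize}
\end{cor}

\noindent
Together with Agol's theorem \cite{Agol}, this describes cubulable hyperbolic groups in purely algebraic terms.

\begin{cor}\label{cor:Hyperbolic}
A group is hyperbolic and acts geometrically on a CAT(0) cube complex if and only if it does not contain $\mathbb{Z}^2$ and one of its finite-index subgroups is a virtual retract of a finitely generated right-angled Artin group.
\end{cor}

\noindent
We do not know whether Theorem \ref{thm:Main} holds for groups which contain $\FZ$; see Question~\ref{question}.

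\paragraph{Outline of the proof.} A retract fails to be convex when it runs diagonally through a product. We remove such products by passing to a quotient of the ambient group. In the next statement, an \emph{orthogonal pair} is a pair of commuting subgroups coming from the two factors of a cubical product (Definition~\ref{def:Pair}).

\begin{thm}\label{thm:Filling}
Let $Y$ be a special complex, $G=\pi_1(Y)$, and $r : G \to H$ a morphism to any group. Let $J_1, \ldots, J_n \leq \ker(r)$ be convex-cocompact subgroups. There exist a finite-index subgroup $G' \leq G$, a special complex $\bar{Y}$ and an epimorphism $\pi : G' \to \pi_1(\bar{Y})$ such that:
\begin{itemize}
	\item[(i)] $\ker(\pi) \leq \ker(r)$;
	\item[(ii)] $\pi$ kills $G' \cap gJ_ig^{-1}$ for all $g \in G$ and $1 \leq i \leq n$;
	\item[(iii)] every orthogonal pair of $\bar{Y}$ is contained in $(\pi(P \cap G'), \pi(Q \cap G'))$ for some orthogonal pair $(P,Q)$ of $Y$.
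\end{itemize}
\end{thm}

\noindent
This plays the role of Wise's special quotient theorem for hyperbolic groups \cite{Wise}, which we do not use. The main external ingredient is instead a theorem of Otto about finite covers of graphs \cite{Otto}.

\medskip \noindent
When $r$ is a retraction, we apply Theorem \ref{thm:Filling} to the factors killed by $r$. In the quotient, the convex hull of $H$ turns out to be cocompact outside finitely many orbits of flats. Closing up these flats produces a new special complex, which retracts onto $H$ by killing the superfluous directions. After a second application of Theorem \ref{thm:Filling}, a finite-index subgroup of $H$ becomes convex-cocompact.

\paragraph{Related work.} The closest earlier results are the cores for relatively quasiconvex subgroups constructed by Sageev and Wise \cite{SW}, and Wise's passage from sparse to compact special complexes \cite{Wise}. In both, the group acting on the cube complex is assumed to be relatively hyperbolic. Several of our tools have precedents. The extra hyperplanes of Section~\ref{section:Adding} serve the same purpose as the walls with turns of Hsu and Wise \cite{HsuWise}. The quotient in Section~\ref{section:Collapsing} is a horizontal quotient in the sense of Abdenbi and Wise \cite{AW}. The hyperbolicity of the cone-off in Section~\ref{section:Hull} is an instance of a criterion of Genevois \cite{GenCone}.

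\section{Preliminary}

\paragraph{Cube complexes.} Let $X$ be a finite-dimensional CAT(0) cube complex. Distances are measured in its one-skeleton. We write $I(x,y)$ for the union of the geodesics between two vertices, and $N_R(\cdot)$ for $R$-neighbourhoods. We use the following standard facts freely.
\begin{itemize}
	\item The hyperplanes separating a vertex from a convex subcomplex $C$ are those separating it from its projection onto $C$.
	\item If $C_1,C_2$ are convex, the projection $C$ of $C_2$ onto $C_1$ is a convex subcomplex, crossed exactly by the hyperplanes which cross both $C_1$ and $C_2$. It is the base of an isometrically embedded \emph{bridge} $C \times [0,d(C_1,C_2)]$ whose other end lies in $C_2$.
	\item The convex hull of a set of vertices is obtained by repeating $\dim(X)$ times the operation of adding all the intervals $I(x,y)$ between its points \cite[Section 6]{BowMedian}.
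	\item If $d(x,x'),d(y,y') \leq R$, then $I(x',y') \subset N_{2R}(I(x,y))$.
\end{itemize}
A subgroup is \emph{convex-cocompact} if it acts cocompactly on some convex subcomplex.

\paragraph{Special complexes.} A \emph{special complex} is a compact, connected, nonpositively curved cube complex whose hyperplanes are embedded and two-sided, and such that any two distinct oriented edges with the same initial vertex
\begin{itemize}
	\item[(S1)] are dual to distinct hyperplanes, and
	\item[(S2)] span a square if these hyperplanes are transverse.
\end{itemize}
A group is virtually compact special if and only if it has a finite-index subgroup which is the fundamental group of such a complex \cite[Section 3]{HW}. A compact connected complex admitting a local isometry to a special complex is special.

\medskip \noindent
Fix a special complex $Y$, with fundamental group $G$ and universal cover $X$. Let $\Gamma$ be the graph whose vertices are the hyperplanes of $Y$ and whose edges record transversality. Denote by $A_\Gamma$ and $C_\Gamma$ the associated right-angled Artin and Coxeter groups. The edges of $X$ are labelled by the vertices of $\Gamma$. According to \cite{HW}, we may regard $X$ as a convex subcomplex of the universal cover of the Salvetti complex of $A_\Gamma$, with $1 \in X$, and $G$ as a subgroup of $A_\Gamma$ acting by left-multiplication.

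\begin{definition}\label{def:Pair}
For a set $S$ of hyperplanes of $Y$, let $Y_S$ be the union of the cubes all of whose edges are dual to hyperplanes in $S$. A \emph{piece} is a connected component of some $Y_S$. For a vertex $x \in X$, set
$$X_S(x)= X \cap x \langle S \rangle \quad \text{and} \quad G_S(x)= G \cap x \langle S \rangle x^{-1}.$$
If every hyperplane in $S$ is transverse to every hyperplane in $T$, then $(G_S(x),G_T(x))$ is an \emph{orthogonal pair}. The pair is \emph{essential} if both groups are non-trivial, in which case $X_{S \cup T}(x) \cong X_S(x) \times X_T(x)$ is a \emph{product region}.
\end{definition}

\noindent
The subcomplex $X_S(x)$ is convex, and its quotient by $G_S(x)$ is a piece. There are finitely many conjugacy classes of orthogonal pairs $(P,Q)$, and each generates a direct product $PQ$. If $Y' \to Y$ is a finite cover, every orthogonal pair of $Y'$ is contained, factor by factor, in an orthogonal pair of $Y$. The components of the preimage of a piece, called its \emph{elevations}, are pieces.

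\medskip \noindent
Given a vertex $x \in X$ and a label $u$, let $x \cdot u$ be the other endpoint of the edge at $x$ labelled by $u$ if there is one, and let $x \cdot u=x$ otherwise. If $u$ and $v$ are transverse, (S2) shows that $u$ is present at $x$ if and only if it is present at $x \cdot v$, and that $x \cdot u \cdot v = x \cdot v \cdot u$. We get a right action of $C_\Gamma$ on the vertices of $X$, which commutes with the action of $G$. The same rule defines an action on the vertices of any complex with a local isometry to $Y$. This is the mechanism behind the canonical completion of \cite{HW} (see also \cite{Shep}), of which our first lemma is a version.

\begin{lemma}\label{lem:Piece}
Every convex-cocompact subgroup $J \leq G$ is the fundamental group of a piece in some finite cover of $Y$.
\end{lemma}

\begin{proof}
Represent $J$ by a local isometry $\iota : D \to Y$ with $D$ compact. Consider the finite cover of $Y$ whose vertices are the pairs of vertices $(y,z) \in Y \times D$, where an edge at $y$ labelled by $u$ lifts to an edge from $(y,z)$ to $(y \cdot u, z \cdot u)$. Call this lift \emph{active} if $z \cdot u \neq z$. Opposite sides of a square are both active or both inactive. The map $z \mapsto (\iota(z),z)$ embeds $D$ in the cover, and the active edges at its vertices are exactly its own edges. So $D$ is a piece of the component containing it.
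\end{proof}

\begin{lemma}\label{lem:Intersection}
For $i=1,2$, let $J_i \leq G$ act on a convex subcomplex $C_i \subset X$ with $n_i$ orbits of vertices. If at least $n_1n_2$ hyperplanes cross both $C_1$ and $C_2$, then $J_1 \cap J_2 \neq \{1\}$.
\end{lemma}

\begin{proof}
The projection $C$ of $C_2$ onto $C_1$ has more than $n_1n_2$ vertices. Reading labels across the bridge gives $\beta \in A_\Gamma$ such that $x\beta \in C_2$ for every vertex $x \in C$. So there are distinct $x,x' \in C$ and elements $g_i \in J_i$ with $x'=g_1x$ and $x'\beta=g_2x\beta$. Hence $g_1=g_2 \neq 1$.
\end{proof}

\begin{lemma}\label{lem:Rectangle}
Let $L$ be the number of vertices of $Y$. Let $x,y,z \in X$ satisfy $d(x,y),d(x,z) \geq L$, and assume that every hyperplane separating $x$ from $y$ is transverse to every hyperplane separating $x$ from $z$. If $S$ and $T$ denote the labels of these two families, then $(G_S(x),G_T(x))$ is an essential pair, whose product region contains $x,y,z$.
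\end{lemma}

\begin{proof}
A geodesic from $x$ to $y$ lies in $X_S(x)$ and contains two vertices in the same $G$-orbit, so $G_S(x) \neq \{1\}$. The same holds for $T$.
\end{proof}

\begin{lemma}\label{lem:Abelian}
The following assertions hold.
\begin{itemize}
	\item[(a)] Let $A \leq G$ be abelian. There are a vertex $p \in X$ and independent elements $z_1, \ldots, z_m \in G$ such that $A^+= \langle A,z_1, \ldots, z_m \rangle$ is free abelian of rank $m$ and acts cocompactly on $F= \hull(A p)$. Moreover, every subset of $\{z_1, \ldots, z_m\}$ generates a group acting cocompactly on a convex subcomplex of $F$.
	\item[(b)] Let $g \in G$ be non-trivial. Either its centraliser $C_G(g)$ is cyclic, or there is an essential pair $(P,Q)$ such that every element of $C_G(g)$ has a positive power in $PQ$.
\end{itemize}
\end{lemma}

\begin{proof}
By Servatius' centraliser theorem \cite{Ser}, we have $A \leq p \langle w_1, \ldots, w_m \rangle p^{-1}$ for some $p \in A_\Gamma$. Here the $w_i$ are cyclically reduced and are not proper powers, their supports are not joins, and these supports are pairwise disjoint and commute. We may assume that $A$ contains an element $a$ all of whose $m$ coordinates are non-zero. Each $\langle w_i \rangle$ acts cocompactly on its convex hull $L_i$, and $\hull(Ap)= p (L_1 \times \cdots \times L_m)$.

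\medskip \noindent
A hyperplane crossing this hull separates $a^{-n}x$ from $a^nx$ for every $x$ and all large $n$, so it crosses $X$. Hence the hull is parallel to its projection onto $X$, and after replacing $p$ with its projection we have $F \subset X$. Since $G$ has finitely many orbits of vertices in $X$, it contains a positive power $z_i$ of $pw_ip^{-1}$. This proves (a).

\medskip \noindent
For (b), take $A= \langle g \rangle$. Let $S$ be the support of $w_1$ and $T$ the set of vertices adjacent to all of $S$. The centraliser of $g$ lies in $p (\langle w_1 \rangle \times \langle T \rangle) p^{-1}$, so each element of $C_G(g)$ has a positive power in $\langle z_1 \rangle \times G_T(p)$. If $G_T(p)$ is trivial then $C_G(g)$ is cyclic. Otherwise $(G_S(p),G_T(p))$ is the required pair.
\end{proof}

\paragraph{Acyclic covers of graphs.} Given a cover of graphs $\Theta' \to \Theta$, a \emph{block} is a connected component of the preimage of a subgraph of $\Theta$.

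\begin{thm}[Otto \cite{Otto}]\label{thm:Otto}
Every finite connected graph has a finite connected cover in which:
\begin{itemize}
	\item[(A1)] the intersection of two blocks is empty or connected, hence a block;
	\item[(A2)] pairwise intersecting blocks have a common vertex;
	\item[(A3)] in a cyclic sequence of four or five blocks where consecutive blocks intersect, two non-consecutive blocks intersect.
\end{itemize}
\end{thm}

\noindent
We call such a cover \emph{acyclic}. Let us explain how this statement is read off from \cite{Otto}. There it is proved that, over every finite graph and for every $N$, there exists a finite groupoid without coset cycles of length between $2$ and $N$. (The corresponding result for groups goes back to \cite{OttoJACM}.) A component of the Cayley graph of this groupoid is a finite cover, and its cosets are the blocks. A coset cycle is a cyclic sequence of blocks $K_i$, together with a component $L_i$ of each $K_{i-1} \cap K_i$, such that $L_i \cap L_{i+1}= \emptyset$ for all $i$. Excluding length two gives (A1). Excluding length three gives (A2) for three blocks, and then for any number by (A1) and induction. Excluding lengths four and five gives (A3).

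\section{Killing convex subgroups}

\subsection{Warm up: graphs of morphisms}\label{section:warmup}

\noindent
Let $\varphi : H \to J$ be any morphism between compact special groups. Its graph is a retract of $H \times J$, and the stabiliser in this retract of a hyperplane coming from $J$ contains $\ker(\varphi)$. If $H=\mathbb{F}_2$ and $J= \mathbb{Z}$, this stabiliser may be infinitely generated. If $\varphi$ is induced by a fibration of a closed hyperbolic $3$-manifold over the circle, it is a distorted surface group. So the hyperplanes of the ambient complex do not cubulate the retract cocompactly.

\medskip \noindent
Here the remedy is to collapse the hyperplanes of $J$. In general, however, a hyperplane crossing such a factor is needed elsewhere in the complex. We therefore add new hyperplanes which avoid the factor before collapsing the old ones, and we do so for one family of disjoint hyperplanes at a time.

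\medskip \noindent
Let $Y$ be a special complex and $c$ a set of pairwise non-transverse hyperplanes. The edges dual to $c$ are the \emph{$c$-edges}, a \emph{$c$-loop} is a closed path of $c$-edges, and a \emph{fibre} is a component of $Y_c$. We keep this vocabulary in complexes mapping to $Y$.

\medskip \noindent
Let $p : Y \to \Theta$ be the map onto the graph dual to $c$. The edges of $\Theta$ are the elements of $c$, and $p$ collapses every edge which is not a $c$-edge. A finite connected cover of $\Theta$ pulls back to a finite connected cover of $Y$. By (S1), $p$ immerses each fibre. By Hall's theorem \cite{Sta}, there is a finite regular cover of $\Theta$, without loops, in which all the fibres of the pull-back embed. In any further cover, the fibres are then identified with blocks.

\subsection{Adding hyperplanes}\label{section:Adding}

\noindent
We first show that, in a suitable cover, the hyperplanes crossed by a loop detect whether it can be pushed into a piece.

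\begin{lemma}\label{lem:Parallel}
Every special complex $Y$ has a finite cover $Y'$ with the following property. Let $D$ be a piece of $Y$ and $D'$ an elevation of $D$. If every edge of a closed path $\gamma \subset Y'$ is dual to a hyperplane crossing $D'$, then the image of $\gamma$ in $Y$ is freely homotopic into $D$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the quotient of $C_\Gamma$ by the intersection of the kernels of all the morphisms to the symmetric group on the vertices of $Y$. It is a finite group acting on these vertices. The intersection is invariant under every endomorphism of $C_\Gamma$. So, for every set of labels $S$, killing the other generators defines a retraction $\rho_S$ of $\Omega$ onto the subgroup $\Omega_S$ generated by $S$. In particular, $\Omega_S \cap \Omega_T= \Omega_{S \cap T}$.

\medskip \noindent
Let $Y'$ be the cover associated with the kernel of $G \to A_\Gamma \to \Omega$. Every vertex $x \in Y'$ has a well-defined image $q(x) \in \Omega$, and it projects to $y_0 \cdot q(x)$, where $y_0 \in Y$ is the image of $1 \in X$.

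\medskip \noindent
Say that $D$ is a component of $Y_S$, and fix a vertex $o \in D'$. Let $x_0,x_1, \ldots$ be the vertices of $\gamma$, and let $u_i \in S$ be the label of the edge from $x_i$ to $x_{i+1}$. Set
$$t_i=q(o)^{-1}q(x_i) \quad \text{and} \quad b_i= \rho_S(t_i)^{-1}t_i.$$
We can go from $o$ to $x_i$ by travelling inside $D'$ and then along a hyperplane labelled by $u_i$. Hence $t_i \in \Omega_S \Omega_{\link(u_i)}$, which gives $b_i \in \Omega_{\link(u_i)}$. It follows that $b_{i+1}=u_i^{-1}b_iu_i=b_i$. Thus $b_0$ belongs to every $\Omega_{\link(u_i)}$, and $b_0^{-1}$ is represented by a word $\beta$ whose letters commute with all the $u_i$.

\medskip \noindent
Lift $\gamma$ to a path in $X$ from $x$ to $gx$, and set $a=u_0u_1 \cdots$. Then
$$(x \cdot \beta) \cdot a = (x \cdot a) \cdot \beta = g (x \cdot \beta),$$
so $x \cdot \beta$ is joined to its $g$-translate by a path with labels in $S$. The image of $x \cdot \beta$ in $Y$ is $y_0 \cdot q(o) \rho_S(t_0)$, which belongs to $D$. Therefore $g$ is conjugate into $\pi_1(D)$.
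\end{proof}

\begin{prop}\label{prop:Adding}
Let $Y$ and $c$ be as above, let $r$ be a morphism defined on $\pi_1(Y)$, and let $\mathcal{D}$ be a family of pieces whose fundamental groups are killed by $r$. There are a finite cover $Y' \to Y$, a finite set $E$, and a special subcomplex $Y^+ \subset Y' \times [0,1]^E$ whose projection to $Y'$ is a homotopy equivalence, such that:
\begin{itemize}
	\item[(a)] every orthogonal pair of $Y^+$ is contained in an orthogonal pair of $Y$;
	\item[(b)] for every elevation $D' \subset Y'$ of a member of $\mathcal{D}$, some $D' \times \{\epsilon\}$ is a piece of $Y^+$;
	\item[(c)] every $c$-loop of $Y^+$ is killed by $r$.
\end{itemize}
\end{prop}

\begin{proof}
Replace $Y$ with the cover given by Lemma \ref{lem:Parallel}, and $\mathcal{D}$ with the family of all its elevations. Then $r$ kills every $c$-loop whose image in $\Theta$ lies in $p(D)$ for some $D \in \mathcal{D}$.

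\medskip \noindent
Let $\Theta_1 \to \Theta$ be a finite cover without loops in which the fibres embed, and let $\Theta_2 \to \Theta_1$ be an acyclic cover. Call a block of $\Theta_2$ \emph{small} if it is a single edge or a component of the preimage of $p(D)$ for some $D \in \mathcal{D}$. If $\Phi$ is a fibre of the pull-back over $\Theta_2$, viewed as a block, and if $K$ is a small block, then $r$ kills every loop in $\Phi \cap K$.

\medskip \noindent
\textbf{The construction.} Let $Y'$ be the pull-back of $Y$ over the mod $2$ homology cover of $\Theta_2$. From now on, $p$ denotes the map $Y' \to \Theta_2$ and $E$ the set of edges of $\Theta_2$. For each $e \in E$, there is a function $f_e$ from the vertices of $Y'$ to $\{0,1\}$ which changes its value exactly across the edges lying over $e$. Let $\Sigma_e$ be the union of the small blocks containing $e$. If $\sigma$ is a cube of $Y'$ with $p(\sigma) \not\subset \Sigma_e$, then $f_e$ is constant on the vertices of $\sigma$. So we can define
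$$I_\sigma= \{ \epsilon \in [0,1]^E \mid \epsilon_e=f_e(\sigma) \text{ whenever } p(\sigma) \not\subset \Sigma_e \} \quad \text{and} \quad Y^+= \bigcup\limits_\sigma \sigma \times I_\sigma.$$
If $\tau$ is a face of $\sigma$, then $I_\sigma \subset I_\tau$. Hence the preimage in $Y^+$ of an interior point of $\sigma$ is the cube $I_\sigma$, and $Y^+ \to Y'$ is a homotopy equivalence.

\medskip \noindent
Each edge of $Y^+$ is labelled by a hyperplane of $Y'$ or by an element of $E$. Declare the following pairs of labels adjacent:
\begin{itemize}
	\item two transverse hyperplanes;
	\item two distinct elements of $E$;
	\item an element $e \in E$ and a hyperplane $w$, unless $w$ is dual to $c$-edges lying over an edge which is not in $\Sigma_e$.
\end{itemize}
The edges at a vertex $(y,\epsilon)$ have distinct labels, and edges spanning a square have adjacent labels. Conversely, consider edges at $(y,\epsilon)$ with pairwise adjacent labels. Those coming from $Y'$ span a cube $\sigma$ in $Y'$. At most one of them is a $c$-edge, and $p(\sigma)$ is the image of this edge if it exists, and is $p(y)$ otherwise. Therefore $\epsilon \in I_\sigma$, and $p(\sigma) \subset \Sigma_e$ for every label $e \in E$ in our family. So our edges span a cube of $Y^+$.

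\medskip \noindent
It follows that the links are flag, that the hyperplanes are embedded, and that (S1) and (S2) hold. The hyperplanes are clearly two-sided, so $Y^+$ is special. Assertion (a) follows by forgetting the labels in $E$.

\medskip \noindent
\textbf{Proof of (b).} The image $p(D')$ lies in a small block $K$. If $e \subset K$, then $K \subset \Sigma_e$ and we set $\epsilon_e=0$. Otherwise $f_e$ is constant on $D'$, and we let $\epsilon_e$ be its value. Then $D' \times \{\epsilon\} \subset Y^+$, and this subcomplex is a piece for the labels which define $D'$.

\medskip \noindent
\textbf{Proof of (c).} A $c$-loop of $Y^+$ projects to a loop $\gamma$ in a fibre $\Phi \subset \Theta_2$. Call a path in $\Phi$ \emph{small} if it lies in a small block.

\begin{claim}\label{claim:Five}
A loop in $\Phi$ which is a concatenation of $n \leq 5$ small paths is killed by $r$.
\end{claim}

\noindent
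Let $K_1, \ldots, K_n$ be the intersections of $\Phi$ with small blocks containing our paths. They are blocks by (A1). We already know the case $n=1$. If $n=2$ or $3$, the $K_i$ have a common vertex by (A2). Join it to each corner of the loop inside the corresponding $K_i \cap K_{i+1}$. This cuts the loop into loops contained in single $K_i$. If $n=4$ or $5$, two non-consecutive $K_i,K_j$ intersect by (A3). A path through $K_i \cap K_j$ then cuts our loop into two loops, each made of fewer than $n$ small paths. The claim follows by induction.

\medskip \noindent
Let $x_0,x_1, \ldots$ be the vertices of $\gamma$, and fix an index $i$. Suppose that the subpath from $x_0$ to $x_i$ crosses an edge $e$ an odd number of times. Then $f_e$ takes different values at the two ends of the corresponding path in $Y^+$, whereas the coordinate $\epsilon_e$ is constant along it. So $x_0$ or $x_i$ belongs to $\Sigma_e$. In other words, $e$ lies in a small block which contains $x_0$ or $x_i$.

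\medskip \noindent
The edges crossed an odd number of times contain a path from $x_0$ to $x_i$. Let $z$ be the terminal vertex of the last edge of this path sharing a small block with $x_0$, or $z=x_0$ if there is none. By (A1), $z$ is joined to each of $x_0$ and $x_i$ by a small path. Thus every $x_i$ is joined to $x_0$ by a concatenation of two small paths. Since edges are small, $\gamma$ is a product of loops to which Claim \ref{claim:Five} applies.
\end{proof}

\subsection{Collapsing hyperplanes}\label{section:Collapsing}

\begin{prop}\label{prop:Collapsing}
Let $Y$ be a special complex and $c$ a set of pairwise non-transverse hyperplanes. There is a finite cover $Y' \to Y$ such that collapsing the $c$-direction of every cube gives a map $\pi : Y' \to \bar{Y}$ onto a special complex. The hyperplanes of $\bar{Y}$ are the hyperplanes of $Y'$ not lying over $c$, with the same transversality relation. Moreover:
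\begin{itemize}
	\item[(a)] $\pi_*$ is surjective, and its kernel is normally generated by the $c$-loops;
	\item[(b)] if $D'$ is an elevation of a piece of $Y$, then $\pi_*(\pi_1(D'))$ is the fundamental group of a piece of $\bar{Y}$ all of whose hyperplanes cross $D'$;
	\item[(c)] every orthogonal pair of $\bar{Y}$ is contained in the image of $(P \cap \pi_1(Y'),Q \cap \pi_1(Y'))$ for some orthogonal pair $(P,Q)$ of $Y$.
\end{itemize}
\end{prop}

\begin{proof}
After passing to a finite cover, we assume that the fibres of $Y$ embed in $\Theta$. Let $Y'$ be the pull-back over an acyclic cover $\Theta' \to \Theta$.

\medskip \noindent
The cubes of $\bar{Y}$ are the cubes of $Y'$ without $c$-edges, up to pushing across $c$-edges. Pushing preserves hyperplanes and their sides, so no cube is folded onto itself and $\bar{Y}$ is a cube complex. The description of its hyperplanes and assertion (a) can be read off from the two-skeleton.

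\medskip \noindent
A vertex $v \in \bar{Y}$ corresponds to a fibre $\Phi_v$, which we identify with a block of $\Theta'$. Let $w$ be a hyperplane of $\bar{Y}$, viewed in $Y'$, and let $w_0$ be its image in $Y$. The image of $w_0$ in $\Theta$ is a connected subgraph, whose edges are the members of $c$ transverse to $w_0$. Let $K_w$ be the block over this subgraph which contains the image of $w$. If $w$ and $w'$ are transverse, then $K_w$ and $K_{w'}$ intersect.

\begin{fact}\label{fact:Push}
If $\bar{Y}$ has an edge from $v$ to $v'$ dual to $w$, then the vertices of $\Phi_v$ at which $w$ is present are those of $\Phi_v \cap K_w$. The corresponding edges are pushed to one another along $\Phi_v \cap K_w$, and $\Phi_v \cap K_w= \Phi_{v'} \cap K_w$.
\end{fact}

\noindent
Indeed, $w$ is present at some vertex of $\Phi_v$, and every such vertex lies in $K_w$. By (S2) in $Y$, an edge dual to $w$ can be pushed along any adjacent edge of $\Phi_v \cap K_w$. This graph is connected by (A1). The other endpoints of the pushed edges give $\Phi_v \cap K_w \subset \Phi_{v'}$, and the fact follows by symmetry.

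\medskip \noindent
\textbf{Specialness.} Fact \ref{fact:Push} gives (S1). Consider edges at $v$ dual to pairwise transverse hyperplanes $w_1, \ldots, w_k$. By (A2) and (A1), the intersection $\Phi_v \cap K_{w_1} \cap \cdots \cap K_{w_k}$ is non-empty and connected. At each of its vertices, the edges dual to the $w_i$ span a cube of $Y'$, and all these cubes are pushed to one another. So our edges span exactly one cube at $v$. This proves that the links of $\bar{Y}$ are flag simplicial complexes and that (S2) holds.

\medskip \noindent
\textbf{Proof of (b).} Let $D \subset Y$ be the image of $D'$, and let $K$ be the block over $p(D)$ containing the image of $D'$. If a fibre $\Phi_v$ meets $D'$, then $\Phi_v \cap D'= \Phi_v \cap K$, because the latter graph is connected and $D$ is a piece. Suppose in addition that a hyperplane $w$ crossing $D'$ is present at $v$. Then $\Phi_v$, $K$ and $K_w$ have a common vertex by (A2). The edge dual to $w$ at this vertex lies in $D'$. So, if $S$ is the set of hyperplanes of $\bar{Y}$ crossing $D'$, every loop of $\bar{Y}_S$ based in $\pi(D')$ lifts to a loop in $D'$. This proves (b).

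\medskip \noindent
\textbf{Proof of (c).} Consider an orthogonal pair of $\bar{Y}$, given by a vertex $v$ and two sets $S,T$. We may assume that every element of $S$ crosses the component of $\bar{Y}_S$ containing $v$, and similarly for $T$. Set $K_T= \bigcap_{t \in T} K_t$, an empty intersection being $\Theta'$. We record a consequence of Fact~\ref{fact:Push} and (A2):
\begin{itemize}
	\item[$(\ast)$] if $v'$ and $v''$ are joined by an edge dual to $w$, then a block meeting $K_w$ meets $\Phi_{v'}$ if and only if it meets $\Phi_{v''}$.
\end{itemize}

\begin{claim}
Up to exchanging $S$ and $T$, we have $\Phi_v \cap K_T \neq \emptyset$.
\end{claim}

\noindent
First assume that $\Phi_v$ meets $K_w$ for every $w \in S \cup T$. Applying (A3) to the cycles $K_s,K_t,K_{s'},K_{t'}$ shows that one of the families $(K_s)_{s \in S}$ and $(K_t)_{t \in T}$ is pairwise intersecting. We conclude by (A2).

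\medskip \noindent
Otherwise, up to exchanging $S$ and $T$, there is some $s \in S$ with $\Phi_v \cap K_s= \emptyset$. Let $v=v_0, v_1, \ldots$ be a path whose edges are dual to $t_1,t_2, \ldots \in T$. By $(\ast)$, every $\Phi_{v_j}$ is disjoint from $K_s$. Set $M_j=K_{t_1} \cap \cdots \cap K_{t_j}$, so that $\Phi_v \cap M_j= \Phi_{v_j} \cap M_j$ by Fact \ref{fact:Push}. We show by induction that this set is non-empty. If it is, then $M_j$ is a block, which meets $K_s$ by (A2). By (A3) applied to $\Phi_{v_j},M_j,K_s,K_{t_{j+1}}$, the blocks $M_j$ and $K_{t_{j+1}}$ intersect. Hence $\Phi_{v_j} \cap M_{j+1} \neq \emptyset$ by (A2), as desired.

\medskip \noindent
Consequently, $\Phi_v$ meets $K_t$ for every $t \in T$. By (A3) applied to $\Phi_v,K_t,K_s,K_{t'}$, the blocks $K_t$ pairwise intersect. The claim follows from (A2).

\medskip \noindent
Fix a vertex $y \in \Phi_v \cap K_T$, viewed in $Y'$. By Fact \ref{fact:Push}, a loop of $\bar{Y}_T$ at $v$ lifts to a path from $y$ which only crosses hyperplanes in $T$. This path stays over a single vertex of $\Theta'$, so it is closed because $\Phi_v$ embeds in $\Theta'$.

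\medskip \noindent
Next, the block $K_T$ meets every $K_s$ by (A2). By $(\ast)$, it meets the fibre of every vertex along a loop of $\bar{Y}_S$ at $v$. By (A1) and (A2), such a loop lifts to a loop at $y$ made of edges dual to $S$ and of $c$-edges lying over $K_T$. In $Y$, the hyperplanes crossed by these lifts are transverse to the images of all the hyperplanes in $T$. So our two families of lifts lie in an orthogonal pair of $Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Filling}.]
By Lemma \ref{lem:Piece}, there is a finite regular cover of $Y$ whose fundamental group meets every conjugate of every $J_i$ in the fundamental group of a piece. So we may assume that the $J_i$ are the fundamental groups of a family of pieces $\mathcal{D}$. Partition the hyperplanes crossing the members of $\mathcal{D}$ into $k$ sets of pairwise non-transverse hyperplanes. We argue by induction on $k$, the case $k=0$ being trivial.

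\medskip \noindent
Let $c$ be one of the $k$ sets. Apply Proposition \ref{prop:Adding}, and then apply Proposition \ref{prop:Collapsing} to $Y^+$ and to the hyperplanes lying over $c$. We get an epimorphism $\pi$ from a finite-index subgroup $G' \leq G$ onto the fundamental group of a special complex, and it satisfies (i) and (iii). In particular, $r$ induces a morphism $\bar{r}$ on the quotient.

\medskip \noindent
By assertions (b) of the two propositions, each $\pi(G' \cap gJ_ig^{-1})$ is conjugate to the fundamental group of a piece. These groups are killed by $\bar{r}$, and the hyperplanes crossing these pieces lie over the other $k-1$ sets. We conclude by composing $\pi$ with the epimorphism given by the induction hypothesis.
\end{proof}

\section{Retracts without $\FZ$}

\noindent
Throughout this section, $Y$ is a special complex with fundamental group $G$ and universal cover $X$, and $r : G \to H$ is a retraction onto a subgroup which does not contain $\FZ$.

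\medskip \noindent
Two elements of a right-angled Artin group either commute or freely generate $\mathbb{F}_2$ \cite{Bau}. Therefore centralisers of non-trivial elements of $H$ are abelian. Every non-trivial element of $H$ lies in a unique maximal abelian subgroup, and maximal abelian subgroups of $H$ are malnormal in $H$.

\subsection{Non-degenerate retractions}

\begin{definition}
The retraction $r$ is \emph{non-degenerate} if, for every essential pair $(P,Q)$, there are subgroups $P_0 \geq P$ and $Q_0 \geq Q$ which commute with each other and which both have non-trivial images under $r$.
\end{definition}

\begin{prop}\label{prop:NonDeg}
Let $J_1, \ldots, J_n \leq \ker(r)$ be convex-cocompact. In Theorem \ref{thm:Filling}, we can arrange that $r(G')=H':= H \cap G'$, that $\pi$ is injective on $H'$, and that $\pi \circ r = \bar{r} \circ \pi$ for a non-degenerate retraction $\bar{r}$ of $\pi_1(\bar{Y})$ onto $\pi(H')$.
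\end{prop}

\begin{proof}
Add to the $J_i$ the fundamental groups of all the pieces killed by $r$, and apply Theorem \ref{thm:Filling}. Replace $G'$ with $G' \cap r^{-1}(H')$ and $\bar{Y}$ with the corresponding finite cover. By (i), $\pi$ is injective on $H'$ and $r$ descends to a retraction $\bar{r}$.

\medskip \noindent
By (iii), an essential pair of $\bar{Y}$ lies in some $(\pi(P \cap G'),\pi(Q \cap G'))$. By (ii), neither $P$ nor $Q$ is killed by $r$. As $H$ is torsion-free, neither are $P \cap G'$ and $Q \cap G'$. So $\bar{r}$ is non-degenerate.
\end{proof}

\begin{lemma}\label{lem:Isolated}
Assume that $r$ is non-degenerate.
\begin{itemize}
	\item[(a)] The group $r(PQ)$ is abelian for every essential pair $(P,Q)$, and $r(C_G(g))$ is abelian for every $g \neq 1$.
	\item[(b)] Let $A,A'$ be maximal abelian subgroups of $H$, centralised respectively by non-trivial elements $g,g' \in G$. If $g=g'$, or if $g \in P$ and $g' \in Q$ for some orthogonal pair $(P,Q)$, then $A=A'$.
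\end{itemize}
\end{lemma}

\begin{proof}
The subgroups $r(P_0)$ and $r(Q_0)$ are non-trivial and commute, so they lie in a single maximal abelian subgroup of $H$. Together with Lemma \ref{lem:Abelian}(b), this proves (a).

\medskip \noindent
In (b), the abelian group $r(C_G(g))$ contains $A$, so it equals $A$. Similarly, $r(C_G(g'))=A'$. This settles the case $g=g'$. In the other case, we get $r(Q_0) \leq A$ and $r(P_0) \leq A'$, hence $A=A'$.
\end{proof}

\subsection{The convex hull of a retract}\label{section:Hull}

\noindent
In this subsection and the next, $r$ is non-degenerate. By Lemma \ref{lem:Isolated}, we can fix pairwise non-conjugate maximal abelian subgroups $A_1, \ldots, A_k \leq H$ such that, for every essential pair $(P,Q)$, the group $r(PQ)$ is conjugate into some $A_i$. Let $A_i^+$ and $F_i= \hull(A_ip_i)$ be given by Lemma \ref{lem:Abelian}(a). Notice that $r(A_i^+)=A_i$.

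\medskip \noindent
Fix a vertex $o \in X$, and set $A_0= \{1\}$ and $F_0= \{o\}$. A \emph{flat} is a subcomplex $hF_i$ with $h \in H$ and $0 \leq i \leq k$. We regard flats as indexed by the cosets $hA_i$, so that distinct cosets give distinct flats. Let $W$ denote the union of all the flats.

\begin{prop}\label{prop:Hull}
There is a constant $R$ such that:
\begin{itemize}
	\item[(a)] if $x$ belongs to a flat $hF_i$ and $y$ to another flat, then $I(x,y)$ meets $N_R(hA_i o)$;
	\item[(b)] $\hull(W) \subset N_R(W)$.
\end{itemize}
In particular, if each $A_i$ has finite index in $A_i^+$, then $H$ is convex-cocompact.
\end{prop}

\begin{proof}
Let $\hat{X}$ be the graph obtained from the one-skeleton of $X$ by joining any two vertices which lie in a common product region or in a common $G$-translate of some $F_i$. Write $\hat{d}$ for its metric, and let $L$ be as in Lemma \ref{lem:Rectangle}.

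\begin{claim}\label{claim:Hyperbolic}
The graph $\hat{X}$ is hyperbolic, and each $I(x,y)$ lies at uniformly bounded Hausdorff distance in $\hat{X}$ from any geodesic of $\hat{X}$ between $x$ and $y$.
\end{claim}

\noindent
By Bowditch's criterion \cite[Proposition 3.1]{BowCurve}, it suffices to check that the connected sets $I(x,y)$ have bounded diameter when $\hat{d}(x,y) \leq 1$, and that they form uniformly thin triangles. The first condition holds because we only coned off convex subcomplexes. For the second, let $m \in I(x,y)$, and let $m',m''$ be its projections onto $I(x,z)$ and $I(z,y)$. A hyperplane separating $m$ from $m'$ is transverse to a hyperplane separating $m$ from $m''$, because $m,x,y,z$ occupy their four quadrants. By Lemma \ref{lem:Rectangle}, $\hat{d}(m, \{m',m''\}) \leq L$. This proves the claim.

\begin{claim}\label{claim:Far}
If $C,C'$ are convex and $\hat{d}(C,C')>L$, then the number of hyperplanes crossing both is uniformly bounded.
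\end{claim}

\noindent
By Lemma \ref{lem:Rectangle} applied to the bridge, the projection of $C'$ onto $C$ has diameter less than $L$. The claim follows since $X$ is uniformly locally finite.

\medskip \noindent
Let $\hat{H}$ be the Cayley graph of $H$ with respect to the union of a finite generating set and of the $A_i$.

\begin{claim}\label{claim:QI}
The orbit map $\hat{H} \to \hat{X}$, $h \mapsto ho$, is a quasi-isometric embedding.
\end{claim}

\noindent
The orbit map is Lipschitz. Choose an $r$-equivariant map from the vertices of $X$ to $H$ which sends $o$ to $1$. There are finitely many $G$-orbits of coned-off subcomplexes. Each of them is cocompact under a subgroup whose image under $r$ is conjugate into some $A_i$. So our map $\hat{X} \to \hat{H}$ is Lipschitz. It is a left inverse of the orbit map, which proves the claim.

\medskip \noindent
\textbf{A chain of flats.} Let $x \in hF_i$ and $y \in h'F_j$ lie in distinct flats. Below, all bounds are independent of $x$ and $y$. Let $h_1, \ldots, h_n$ be a shortest path in $\hat{H}$ from $hA_i$ to $h'A_j$. Set $x_0=x$, $x_{n+1}=y$, and $x_s=h_so$ for $1 \leq s \leq n$. For $0 \leq s \leq n$, let $\alpha_s$ be a geodesic of $X$ from $x_s$ to $x_{s+1}$.

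\medskip \noindent
Set $E_0=hF_i$ and $E_n=h'F_j$. For $0<s<n$, set $E_s=h_sF_l$ if $h_s^{-1}h_{s+1} \in A_l$ for some $l \geq 1$, and $E_s=h_sF_0$ otherwise. The endpoints of $\alpha_s$ lie at bounded distance from $E_s$, so all but boundedly many hyperplanes crossing $\alpha_s$ cross $E_s$. By minimality of our path, the unbounded flats among the $E_s$ are pairwise distinct. By malnormality, they correspond to pairwise distinct maximal abelian subgroups of $H$.

\medskip \noindent
For $1 \leq s \leq n$, set
$$C_s^-= \hull(\alpha_0 \cup \cdots \cup \alpha_{s-1}) \quad \text{and} \quad C_s^+= \hull(\alpha_s \cup \cdots \cup \alpha_n).$$
By Claim \ref{claim:QI}, the sequence $x_1, \ldots, x_n$ is a uniform quasi-geodesic in $\hat{X}$. Convex hulls are obtained by adding intervals boundedly many times. So, by Claim \ref{claim:Hyperbolic}, $C_s^-$ and $C_s^+$ lie in bounded $\hat{d}$-neighbourhoods of $\{x_1, \ldots, x_s\}$ and $\{x_s, \ldots, x_n\}$ respectively. It follows that $\hat{d}(C_s^-,C_t^+)$ tends to infinity with $t-s$, uniformly.

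\begin{claim}\label{claim:Both}
The number of hyperplanes crossing both $C_s^-$ and $C_s^+$ is bounded.
\end{claim}

\noindent
Fix a large constant $M$. By Claim \ref{claim:Far}, only boundedly many of these hyperplanes cross $C_{s-M}^-$ or $C_{s+M}^+$, when these sets are defined. Up to boundedly many further exceptions, the others cross two flats $E_a,E_b$ with $s-M \leq a<s \leq b<s+M$. If there were too many of them, Lemma \ref{lem:Intersection} would give a non-trivial element centralising the maximal abelian subgroups of both $E_a$ and $E_b$. This contradicts Lemma \ref{lem:Isolated}(b), and the claim is proved.

\medskip \noindent
A hyperplane separating $x_1$ from $I(x,y)$ crosses both $C_1^-$ and $C_1^+$. Since $x_1 \in hA_io$, assertion (a) follows.

\begin{claim}\label{claim:Close}
For all $m \in I(x,y)$ and $1 \leq s \leq n$, one of $d(m,C_s^-)$ and $d(m,C_s^+)$ is bounded.
\end{claim}

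\noindent
Let $m^\pm$ be the projection of $m$ onto $C_s^\pm$. A hyperplane separating $m$ from $m^-$ separates $\{m,y\}$ from $\{x,x_s\}$, and a hyperplane separating $m$ from $m^+$ separates $\{m,x\}$ from $\{y,x_s\}$. So the former crosses $C_s^+$, the latter crosses $C_s^-$, and they are transverse. Thus $m^-,m,m^+$ are three corners of a rectangle, whose fourth corner $q$ belongs to $C_s^- \cap C_s^+$. By Claim \ref{claim:Both}, $d(q,x_s)$ is bounded.

\medskip \noindent
Suppose that both sides of the rectangle are long. Lemma \ref{lem:Rectangle}, applied to $q,m^-,m^+$, gives an essential pair $(G_S(q),G_T(q))$. Its product region lies in a bounded $\hat{d}$-neighbourhood of $x_s$. The hyperplanes separating $q$ from $m^-$ cross both $X_S(q)$ and $C_s^-$. By Claim \ref{claim:Far}, if $M'$ is a large enough constant, all but boundedly many of them cross a flat $E_a$ with $s-M' \leq a<s$. By Lemma \ref{lem:Intersection}, $G_S(q)$ contains a non-trivial element centralising the maximal abelian subgroup of one of these flats. Similarly, $G_T(q)$ contains a non-trivial element centralising the maximal abelian subgroup of some $E_b$ with $b \geq s$. This contradicts Lemma \ref{lem:Isolated}(b), and the claim is proved.

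\medskip \noindent
\textbf{Proof of (b).} Let $\Delta$ be the bound in Claim \ref{claim:Close}, and let $m \in I(x,y)$. If $m$ is $\Delta$-close to $C_1^-$ or $C_n^+$, it is at bounded distance from $E_0$ or $E_n$. Otherwise, there is some $1 \leq s<n$ such that $m$ is $\Delta$-close to both $C_s^+$ and $C_{s+1}^-$. A hyperplane separating $m$ from $\alpha_s$ either separates $m$ from one of these two sets, or crosses both $C_s^-$ and $C_s^+$. By Claim \ref{claim:Both}, $m$ is at bounded distance from $\hull(\alpha_s)$, and so from $E_s$.

\medskip \noindent
Flats are convex, so we have shown that all the intervals between vertices of $W$ lie in a uniform neighbourhood of $W$. Adding intervals $\dim(X)$ times gives (b). Finally, if each $A_i$ has finite index in $A_i^+$, then $H$ acts cocompactly on $W$, and hence on its convex hull.
\end{proof}

\subsection{Closing up the flats}

\noindent
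The quotient of $\hull(W)$ by $H$ is compact except for ends which follow the flats. We now wrap these ends around tori. In the resulting group, $H$ has a retraction which kills the extra directions of the flats. The original retraction need not have this property.

\begin{prop}\label{prop:Closing}
There is a special complex $Y_1$ whose fundamental group $G_1$ is obtained from $H$ by amalgamating, for each $1 \leq i \leq k$, an abelian group $A_i \times B_i$ along $A_i$. Moreover, each $B_i$ is convex-cocompact in $G_1$.
\end{prop}

\begin{proof}
Set $V= \hull(W)$. For $i \geq 1$, set $U_i= \hull(N_{R+1}(F_i))$ and $V_i=V \cap U_i$. The group $A_i^+$ acts cocompactly on $U_i$. By Proposition \ref{prop:Hull}(a), there is some $R_1 \geq R$ such that translates $hU_i$ indexed by distinct cosets $hA_i$ only meet inside $N_{R_1}(Ho)$.

\medskip \noindent
Let $Z_0$ be the union of the cubes of $V$ having a vertex in $N_{R_1}(Ho)$. Increasing $R_1$, we assume that $Z_0$ is connected and meets each $F_i$. By Proposition \ref{prop:Hull}(a) again, $A_i$ acts cocompactly on $Z_0 \cap U_i$. Choose a connected $A_i$-cocompact subcomplex $Z_i \subset V_i$ containing $Z_0 \cap U_i$, and set
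$$Z=Z_0 \cup HZ_1 \cup \cdots \cup HZ_k.$$
This subcomplex is connected and $H$-cocompact, and $Z \cap U_i=Z_i$.

\begin{claim}\label{claim:Finite}
The hyperplanes crossing $V_i$ form finitely many $A_i$-orbits.
\end{claim}

\noindent
The complex $V$ is the convex hull of the coarsely connected set $H \{o,p_1, \ldots, p_k\}$. So a hyperplane crossing $V_i$ passes at bounded distance from some $ho$, and also from some $x \in F_i$. As its carrier is convex, it passes at bounded distance from every point of $I(x,ho)$. By Proposition \ref{prop:Hull}(a), it passes at bounded distance from $A_io$. This proves the claim.

\medskip \noindent
Among the elements $z_j \in A_i^+$ of Lemma \ref{lem:Abelian}(a), choose some which span a complement of $A_i \otimes \mathbb{Q}$. Let $B_i$ be generated by their $N$th powers. Then $A_i \times B_i$ has finite index in $A_i^+$, and it acts cocompactly on $V_i^+= \hull(B_iV_i) \subset U_i$.

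\begin{claim}\label{claim:Deep}
If $N$ is sufficiently divisible, then $A_i \backslash Z_i$ embeds into $(A_i \times B_i) \backslash V_i^+$, and every cube of $V_i^+$ with a vertex in $Z_i$ lies in $V_i$.
\end{claim}

\noindent
Quotients of $A_i^+$ are finitely generated abelian groups. So, given finitely many cosets of subgroups of $A_i^+$, none containing $1$, we can choose $N$ so that $B_i$ avoids them all. The first assertion follows by avoiding the finitely many cosets $zA_i \neq A_i$ such that $zZ_i$ meets $Z_i$.

\medskip \noindent
For the second, let $u$ be a hyperplane dual to an edge at a vertex of $Z_i$, and let $u'$ be a hyperplane crossing $V_i$. The set $\{z \in A_i^+ \mid zu' \in A_iu\}$ is empty or a coset of a subgroup, and it only depends on the $A_i$-orbits of $u$ and $u'$. By Claim \ref{claim:Finite}, there are finitely many such cosets. We make $B_i$ avoid those which do not contain $1$.

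\medskip \noindent
Now take an edge of $V_i^+$ at a vertex of $Z_i$, dual to $u$. All the $B_i$-translates of $V_i$ contain $F_i$, so their union is connected and $u$ crosses one of them. By our choice of $B_i$, the hyperplane $u$ crosses $V_i$. As $V_i$ is convex, the edge lies in $V_i$, and so does every cube spanned by such edges. This proves the claim.

\medskip \noindent
Let $Y_1$ be the compact complex obtained by attaching each $(A_i \times B_i) \backslash V_i^+$ to $H \backslash Z$ along the map $A_i \backslash Z_i \to H \backslash Z$. We check that the natural map $Y_1 \to Y$ is a local isometry, by identifying each link of $Y_1$ with a link in a convex subcomplex of $X$.
\begin{itemize}
	\item At a vertex outside $H \backslash Z$, the link is a link of some $V_i^+$.
	\item Let $x \in Z \cap N_{R_1}(Ho)$. Then $Z$ contains every cube of $V$ at $x$. If $x \in hZ_i$, Claim~\ref{claim:Deep} shows that every cube of $hV_i^+$ at $x$ lies in $Z \cap hU_i=hZ_i$. So nothing is attached at $x$, and the link is that of $x$ in $V$.
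	\item Let $x \in Z \setminus N_{R_1}(Ho)$. By Proposition \ref{prop:Hull}(b), $x$ is $R$-close to a flat $hF_i$ with $i \geq 1$. So every cube at $x$ lies in $hU_i$, and $x$ belongs to no other translate $h'U_j$. Hence every cube of $Z$ at $x$ lies in $hZ_i$, and the link is that of $x$ in $hV_i^+$.
\end{itemize}
Thus $Y_1$ is special and $G_1= \pi_1(Y_1)$ injects into $G$.

\medskip \noindent
Since $Z$ and the $Z_i$ are connected, the maps $\pi_1(H \backslash Z) \to H$ and $\pi_1(A_i \backslash Z_i) \to A_i$ are surjective. Their kernels die in $G$, and hence in $G_1$. Van Kampen's theorem now gives the required decomposition of $G_1$. Finally, the universal cover of $Y_1$ is a convex subcomplex of $X$ containing $F_i$, so $B_i$ is convex-cocompact by Lemma \ref{lem:Abelian}(a).
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:Main}.]
We are free to replace $H$ with a finite-index subgroup. If $r : G \to H$ is a retraction and $G' \leq G$ has finite index, then $r$ retracts $G' \cap r^{-1}(H \cap G')$ onto $H \cap G'$. So we may assume that $H$ is a retract of the fundamental group of a special complex. By Proposition \ref{prop:NonDeg}, we may also assume that the retraction is non-degenerate. Let $Y_1$ and $G_1$ be given by Proposition \ref{prop:Closing}, and let $r_1 : G_1 \to H$ be the retraction which kills the $B_i$.

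\begin{claim}\label{claim:Elliptic}
For every essential pair $(P,Q)$ of $Y_1$, the group $PQ$ is conjugate into $H$ or into some $A_i \times B_i$.
\end{claim}

\noindent
Consider the Bass--Serre tree of $G_1$. The $A_i$ form a malnormal family in $H$, so the fixed set of a non-trivial element has diameter at most two. In particular, no $\mathbb{Z}^2$ contains a loxodromic element, since otherwise one of its non-trivial elements would fix the axis. So the elements of $P$ are elliptic. The group $Q$ preserves the bounded fixed set of a non-trivial element of $P$, hence it fixes a vertex. In turn, the fixed set of $Q$ is non-empty, bounded and $P$-invariant. So $PQ$ fixes a vertex, which proves the claim.

\medskip \noindent
Apply Proposition \ref{prop:NonDeg} to $r_1$ and to the subgroups $B_i$. We get an epimorphism $\pi : G_1' \to \pi_1(\bar{Y})$ and a non-degenerate retraction $\bar{r}$ of $\pi_1(\bar{Y})$ onto a copy $\bar{H}$ of a finite-index subgroup of $H$. If $(P,Q)$ is an essential pair of $Y_1$, Claim \ref{claim:Elliptic} shows that $PQ \cap \ker(r_1)$ is trivial or conjugate into some $B_i$. So its intersection with $G_1'$ is killed by $\pi$. In other words, $\bar{r}$ is injective on $\pi(PQ \cap G_1')$. By assertion (iii) of Theorem \ref{thm:Filling}, $\bar{r}$ is injective on $\bar{P}\bar{Q}$ for every essential pair $(\bar{P},\bar{Q})$ of $\bar{Y}$.

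\medskip \noindent
Let $A$ be a non-trivial maximal abelian subgroup of $\bar{H}$, and let $A^+ \leq \pi_1(\bar{Y})$ be given by Lemma \ref{lem:Abelian}(a). By Lemma \ref{lem:Abelian}(b), either $A^+$ is cyclic, or one of its finite-index subgroups lies in some $\bar{P}\bar{Q}$ and therefore embeds into $\bar{r}(A^+)=A$. In both cases, $A$ has finite index in $A^+$. By Proposition \ref{prop:Hull}, $\bar{H}$ acts cocompactly on a convex subcomplex of the universal cover of $\bar{Y}$. The quotient is a special complex with fundamental group $\bar{H}$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:Characterisation} and \ref{cor:Hyperbolic}.]
In Corollary \ref{cor:Characterisation}, the first assertion implies the second by \cite{HW}, and the second implies the third. The third implies the first by \cite{HWY} and Theorem~\ref{thm:Main}.

\medskip \noindent
A hyperbolic group acting geometrically on a CAT(0) cube complex contains no $\mathbb{Z}^2$ and is virtually compact special \cite{Agol}, which gives one direction of Corollary \ref{cor:Hyperbolic}. Conversely, a group satisfying the algebraic condition is virtually compact special by Corollary \ref{cor:Characterisation}, and hence hyperbolic since it contains no $\mathbb{Z}^2$ \cite{GenRel}. Finally, a hyperbolic group acts geometrically on a CAT(0) cube complex as soon as one of its finite-index subgroups does \cite[Chapter 7]{Wise}.
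\end{proof}

\noindent
Theorem \ref{thm:Filling} and Proposition \ref{prop:NonDeg} apply to arbitrary retracts. The absence of $\FZ$ is used from Lemma \ref{lem:Isolated} onwards, in order to isolate the flats from one another. Without it, a non-abelian factor may be sent by $r$ into the centre of a non-abelian subgroup of $H$, and our argument does not show how to modify $r$ so as to kill this factor. The general case remains open.

\begin{question}\label{question}
Is every virtual retract of a finitely generated right-angled Artin group virtually compact special?
\end{question}

\addcontentsline{toc}{section}{References}

{\footnotesize
\begin{thebibliography}{DFWZ23}

\bibitem[AW23]{AW} B. Abdenbi and D. Wise. The Hrushovski property for compact special cube complexes. arXiv:2309.15974, 2023.

\bibitem[Ago13]{Agol} I. Agol. The virtual Haken conjecture. With an appendix by I. Agol, D. Groves and J. Manning. \emph{Doc. Math.}, 18, 2013.

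\bibitem[Bau81]{Bau} A. Baudisch. Subgroups of semifree groups. \emph{Acta Math. Acad. Sci. Hungar.}, 38, 1981.

\bibitem[Bow13]{BowMedian} B. Bowditch. Coarse median spaces and groups. \emph{Pacific J. Math.}, 261, 2013.

\bibitem[Bow14]{BowCurve} B. Bowditch. Uniform hyperbolicity of the curve graphs. \emph{Pacific J. Math.}, 269, 2014.

\bibitem[DFWZ23]{DFWZ} S. Douba, B. Fl\'echelles, T. Weisman and F. Zhu. Cubulated hyperbolic groups admit Anosov representations. arXiv:2309.03695, 2023.

\bibitem[Gen20]{Gen} A. Genevois. Special cube complexes revisited: a quasi-median generalisation. arXiv:2002.01670, 2020.

\bibitem[Gen21a]{GenRel} A. Genevois. Algebraic characterisation of relatively hyperbolic special groups. \emph{Israel J. Math.}, 241, 2021.

\bibitem[Gen21b]{GenCone} A. Genevois. Coning-off CAT(0) cube complexes. \emph{Ann. Inst. Fourier}, 71, 2021.

\bibitem[HW08]{HW} F. Haglund and D. Wise. Special cube complexes. \emph{Geom. Funct. Anal.}, 17, 2008.

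\bibitem[HW15]{HsuWise} T. Hsu and D. Wise. Cubulating malnormal amalgams. \emph{Invent. Math.}, 199, 2015.

\bibitem[HWY26]{HWY} X. Huang, X. Wu and S. Ye. Virtual inheritance properties of graph products. arXiv:2606.14148, 2026.

\bibitem[Min12]{Min} A. Minasyan. Hereditary conjugacy separability of right angled Artin groups and its applications. \emph{Groups Geom. Dyn.}, 6, 2012.

\bibitem[Ott12]{OttoJACM} M. Otto. Highly acyclic groups, hypergraph covers, and the guarded fragment. \emph{J. ACM}, 59, 2012.

\bibitem[Ott24]{Otto} M. Otto. Acyclicity in finite groups and groupoids. arXiv:1806.08664, version of February 2024.

\bibitem[SW15]{SW} M. Sageev and D. Wise. Cores for quasiconvex actions. \emph{Proc. Amer. Math. Soc.}, 143, 2015.

\bibitem[Ser89]{Ser} H. Servatius. Automorphisms of graph groups. \emph{J. Algebra}, 126, 1989.

\bibitem[She23]{Shep} S. Shepherd. Imitator homomorphisms for special cube complexes. \emph{Trans. Amer. Math. Soc.}, 376, 2023.

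\bibitem[Sta83]{Sta} J. Stallings. Topology of finite graphs. \emph{Invent. Math.}, 71, 1983.

\bibitem[Wis21]{Wise} D. Wise. \emph{The structure of groups with a quasiconvex hierarchy}. Annals of Mathematics Studies 209, Princeton University Press, 2021.

\end{thebibliography}}

\end{document}
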